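\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Supp}{Supp}

\title[The L\^e--Ramanujam Theorem for Non-normal Hypersurfaces]
{The L\^e--Ramanujam Theorem \\ for Non-normal Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F(x,t)$ be a family of hypersurface germs in $\C^n$. Suppose that its
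critical locus has a Whitney stratification, containing the $t$-axis, on each
stratum of which the Euler characteristic of the Milnor fibre is constant. We
prove that for $n\ge 4$ the Milnor fibration does not depend on $t$, whatever
the dimension of the critical locus. For $n=3$ we prove that every family of
non-isolated surface singularities with constant L\^e numbers is topologically
trivial. The fundamental groups, which obstruct the classical argument, are
controlled by log minimal models and by a local Lefschetz theorem.
\end{abstract}
\maketitle

This paper extends the L\^e--Ramanujam theorem to critical loci of arbitrary
dimension, in the following form.

\begin{thm}\label{main}
Let $F:(\C^n\times\C,0)\to(\C,0)$ be a reduced holomorphic germ whose critical
locus $\Sigma$ contains the $t$-axis $T$, and put $f_t(x)=F(x,t)$. Suppose that
$\Sigma$ has a Whitney stratification, with $T$ as a stratum, such that the
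Euler characteristic of the Milnor fibre of $F$ is constant on each stratum.
\begin{enumerate}
\item[(i)] If $n\ge4$, the Milnor fibrations of the $f_t$ at the origin are
isomorphic for all small $t$.
\item[(ii)] If $n=3$ and $\Sigma\ne T$, then $F$ is topologically trivial
along $T$.
\end{enumerate}
\end{thm}

For surfaces no stratification is needed, and two numbers suffice.

\begin{thm}\label{le}
Let $f_t:(\C^3,0)\to(\C,0)$ be a holomorphic family such that $f_0$ has a
one-dimensional critical locus. If the L\^e numbers $\lambda^0(f_t)$,
$\lambda^1(f_t)$ with respect to some system of coordinates are defined and
independent of $t$, then the family is topologically trivial along $T$.
\end{thm}

When $\Sigma=T$, the hypothesis of theorem \ref{main} says that the Milnor
number is constant. Then (i) is the theorem of L\^e and Ramanujam \cite{LR}.
Topological triviality for $n=3$ was proved by Parusi\'nski \cite{Pa} for
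families $f(x)+tg(x)$, and in general in the recent preprint \cite{OA}. This is
the case left out of (ii); we do not use it. Note that no Whitney condition is
imposed on the hypersurface $F\inv(0)$, so the isotopy lemmas do not apply to it.
For instance $y(z^5+ty^6z+y^7x+x^{15})$ satisfies the hypothesis of theorem
\ref{main}, although its second factor is not Whitney equisingular \cite{BS}.

For non-isolated singularities the basic result is due to Massey
\cite[Chapter 9]{Ma1}. If the L\^e numbers are constant, then so is
\begin{enumerate}
\item the Milnor fibration, provided $\operatorname{codim}\Sigma\ge4$;
\item its fibre homotopy type, provided $\operatorname{codim}\Sigma\ge3$;
\item the homology of the Milnor fibre, in all cases.
\end{enumerate}
Codimension two, the case of non-normal hypersurfaces, is different because the
Milnor fibre need not be simply connected. It is the main case of theorem
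\ref{main}.

Massey also asked whether constant L\^e numbers imply constant topological type.
Fern\'andez de Bobadilla showed that the answer is negative in general \cite{B1},
and positive for one-dimensional critical loci when $n\ge5$ \cite{B2}. For
surfaces, positive answers were known when the normalization is smooth \cite{BP}
and for certain Newton non-degenerate families; see \cite{ET}, where the general
case is stated as open. Theorem \ref{le} settles the question for surfaces.

Section \ref{Ineq} proves an inequality for families of normal surfaces with
boundary and describes the case of equality. The idea of comparing a nearby
Euler characteristic with the logarithmic Miyaoka--Yau inequality on a minimal
model is taken from \cite{OA}. There it is combined with Okuma's simultaneous
resolution theorem for Gorenstein surfaces. This is not available for a
normalization, which need not even be Cohen--Macaulay, so we construct a locally
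trivial model directly. In section \ref{Triv} we prove theorem \ref{le} by gluing
a controlled vector field with the Kuo vector field, as in \cite{Pa}. Section
\ref{Lef} contains a Lefschetz-type theorem, which makes an induction on the
dimension possible. The induction starts with surfaces and is carried out in
section \ref{Fib}.

\begin{notation}
We write $X=F\inv(0)$. The gradient of $F$ is $\p F$, its gradient in $x$ is
$\p_xF$, and its Milnor fibre at $p\in X$ is $M_p$. We call $F$
\emph{topologically trivial along $T$} if there is a homeomorphism germ
$h(x,t)=(h_t(x),t)$ with $h_t(0)=0$ and $F(h(x,t))=f_0(x)$. Milnor fibrations
are \emph{isomorphic} if they are so as smooth bundles over the circle, the fibre
being the open Milnor fibre. A map is \emph{$k$-connected} if it is bijective on
$\pi_i$ for $i<k$ and onto on $\pi_k$. Strata are connected and complex
analytic. For a germ $Z$ with a function $t$, the set $Z_t$ is the fibre over $t$
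in a small closed ball $B_\eps$, where $|t|\ll\eps$.
\end{notation}

\bigskip
\section{An Inequality for Families of Surfaces}\label{Ineq}

We use the terminology of \cite{KM}, and the minimal model program for projective
morphisms over an analytic germ \cite{Fu,EH}.

\begin{thm}\label{ineq}
Let $(Z,0)$ be a normal threefold germ with a function $t:(Z,0)\to(\C,0)$. Let
$D\subset Z$ be a reduced divisor and $T\subset D$ a curve on which $t$ is
finite. Suppose that
\begin{enumerate}
\item[(a)] outside $T$, both $Z$ and $D$ are smooth and $t$ is a submersion on
them;
\item[(b)] $K_Z+C$ is Cartier for some effective integral divisor $C$ with
support $D$.
\end{enumerate}
Then $\chi(Z_t\setminus D_t)\ge0$ for $t\ne0$. If equality holds, there is a
projective modification $\pi:Y\to Z$, isomorphic over $Z\setminus T$, such that
$\pi\inv(D)$ is a divisor and the pair $(Y,\pi\inv(D))$ is locally analytically
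trivial over the $t$-disc.
\end{thm}

\begin{proof}
The fibre $Z_0$ is reduced, so a base change $t=s^k$ preserves normality. It also
preserves the hypotheses and the number $\chi=\chi(Z_t\setminus D_t)$. We allow
such a base change, keep the letter $t$ for the parameter, and undo the base
change in step 5.

Let $\pi:Y\to Z$ be a normal modification, isomorphic over $Z\setminus T$. Let
$Y_0$ be the divisor of $t$. Let $\Delta$ be the sum of the strict transform of
$D$ and of the exceptional prime divisors not contained in $Y_0$. The fibres of
$\pi$ are connected and $T\subset D$, so
$Y_t\setminus\Delta\simeq Z_t\setminus D_t$ for small $t\neq0$. For $y\in Y_0$ let
$e(y)$ be the Euler characteristic of the complement of $\Delta$ in the Milnor
fibre of $t$ at $y$. Nearby cycles commute with proper direct images, hence
\begin{equation}\label{euler}
\chi=\int_{\pi\inv(0)}e\,d\chi .
\end{equation}

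\emph{Step 1. A minimal model.}
By semistable reduction \cite{KKMS} we may take $Y$ smooth and projective over
$Z$, with $\Delta+Y_0$ a reduced divisor with simple normal crossings. Nothing
has to be modified over $Z\setminus T$, where this already holds. Run the
$(K_Y+\Delta+Y_0)$-minimal model program over $Z$. By (b),
\begin{equation}\label{G}
K_Y+\Delta=\pi^*(K_Z+C)-G ,
\end{equation}
where $G$ is supported on $\Delta$ and on exceptional divisors. So every flipping
curve meets the boundary, and the program ends by special termination in
dimension three. We may therefore assume that $Y$ is $\Q$-factorial,
$(Y,\Delta+Y_0)$ is dlt, $Y_0$ is reduced, and $K_Y+\Delta$ is $\pi$-nef.

Let $V_i$ be the exceptional components of $Y_0$. They are normal projective
surfaces. Let $B_i\subset V_i$ be the reduced curve cut out by the other
components of $\Delta+Y_0$, and put $V_i^\circ=V_i\setminus B_i$. Along
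$V_i^\circ$ the divisor $V_i$ is Cartier, so adjunction gives
$(K_Y+\Delta)|_{V_i}\equiv K_{V_i}+B_i$, with no fractional part. The pair
$(V_i,B_i)$ is dlt and $K_{V_i}+B_i$ is nef. The logarithmic Miyaoka--Yau
inequality \cite{La} bounds $(K_{V_i}+B_i)^2$ by three times the orbifold Euler
number of $V_i^\circ$, which is at most $\chi(V_i^\circ)$. Thus
\begin{equation}\label{bmy}
0\le (K_Y+\Delta)^2\cdot V_i\le3\chi(V_i^\circ).
\end{equation}

\emph{Step 2. If $(K_Y+\Delta)^2\cdot V_i>0$ for some $i$, then $\chi>0$.}
In \eqref{G}, the divisor $-G$ is $\pi$-nef and $\pi_*G=C-D\ge0$. Moreover $G$
meets $\pi\inv(0)$, since it is not numerically trivial. By the negativity lemma
\cite[3.39]{KM}, $G$ is effective and $\pi\inv(0)\subset\Supp G$. Hence a point
$y\in\pi\inv(0)$ lies either in some $V_i^\circ$, or on at least two components
of $\Delta+Y_0$.

In the first case $e(y)$ is the Euler characteristic of a smoothing of a normal
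surface germ. Such a smoothing has $b_1=0$ by \cite{GS}, so $e(y)\ge1$.

In the second case $e(y)=0$. To see this, take an abelian cover of $(Y,y)$,
\'etale in codimension one, on which the components through $y$ become Cartier.
The pulled back pair is dlt, so the intersection of these components is a smooth
curve or a reduced point \cite[4.16]{Ko}. Hence the cover is smooth and the
components are coordinate planes. We may choose the coordinates so that the group
acts diagonally and $t$ is a monomial. Rotate the coordinate of a component of
$\Delta$ or, if there is none, two coordinates of components of $Y_0$ in opposite
directions. This gives a circle action without fixed points on the space whose
Euler characteristic is $e(y)$.

Now \eqref{euler} and \eqref{bmy} give $\chi\ge\sum\chi(V_i^\circ)>0$. From here
on we may assume that
\begin{equation}\label{zero}
(K_Y+\Delta)^2\cdot V_i=0\qquad\text{for all } i .
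\end{equation}

\emph{Step 3. Contracting the $V_i$.}
Let $m(K_Y+\Delta)$ be Cartier and fix a rational number $0<a<1/(6m+1)$. Run the
minimal model program over $Z$ for the klt pair $(Y,(1-a)\Delta)$. We have
\[
K_Y+(1-a)\Delta=(1-a)(K_Y+\Delta)+aK_Y .
\]
A negative extremal ray is therefore $K_Y$-negative, and it is spanned by a curve
$\Gamma$ with $-K_Y\cdot\Gamma\le6$. Then
$0\le(K_Y+\Delta)\cdot\Gamma<6a/(1-a)<1/m$, so $(K_Y+\Delta)\cdot\Gamma=0$. Thus
every step is crepant for $K_Y+\Delta$, and $m(K_Y+\Delta)$ stays Cartier and
nef.

At the end both $K+\Delta$ and $K+(1-a)\Delta$ are nef. Put $c=1-a/2$, and let
$W\to Z$ be the ample model of $K+c\Delta$, given by the base point free theorem.
The curves contracted by this last map are trivial for both $K$ and $\Delta$.
Hence $K_W$ and $\Delta_W$ are $\Q$-Cartier, $K_W+\Delta_W$ is crepant to
$K_Y+\Delta$, the space $W$ is klt, and $(W,\Delta_W+W_0)$ is log canonical.

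If some $V_i$ survived on $W$, the restriction of $K_W+\Delta_W$ to it would be
nef, and also the sum of an ample and an effective divisor. This contradicts
\eqref{zero}. So $W_0$ is the strict transform of $Z_0$. Finally,
$K_W+c\Delta_W$ is the pull-back of $K_Z+C$ minus a divisor $G'$ supported on
$\Delta_W$, whose image $C-cD$ is effective and nonzero. By the negativity lemma
the fibre of $W$ over $0$ lies in $\Delta_W$.

\emph{Step 4. The local structure of $W$.}
We use the classification of log canonical surface germs with reduced boundary
\cite[4.15]{KM}; in particular such a boundary is smooth or has a node. Apply it
to a slice through a general point of $\Delta_W\cap W_0$. As $W_0$ is Cartier,
$W$ is smooth at this point and $\Delta_W+W_0$ has normal crossings there.

Now let $y$ be any point over $0$. Let $\widetilde W\to(W,y)$ be a Galois cover,
\'etale in codimension one, on which $K_W$ and $\Delta_W$ become Cartier. Let
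$z=0$ be an equation of the preimage of $\Delta_W$. The germ $\widetilde W$ is
klt, hence Cohen--Macaulay. So the surface $\{t=0\}$ is normal and the curve
$\{z=t=0\}$ is reduced. By adjunction they form a log canonical pair. Therefore
$(z,t):\widetilde W\to\C^2$ is a flat deformation of a smooth curve or of a node.
In the first case it is a submersion and $e(y)=0$. In the second case
\[
\widetilde W\simeq\{uv=P(z,t)\},\qquad P(z,0)\not\equiv0 .
\]
The cover is \'etale over the smooth space $W\setminus\Delta_W$. Projecting to
the $z$-line, we see that $e(y)$ times the degree of the cover is the number of
small nonzero roots of $P(\cdot,t)$. Thus $e(y)\ge0$, with equality if and only
if $P$ is a unit times a power of $z$.

Since $e$ vanishes at all but finitely many points, \eqref{euler} for $W$ gives
$\chi\ge0$. If $\chi=0$, then each $\widetilde W$ carries a holomorphic vector
field $\xi$, tangent to $\{z=0\}$, with $\xi(t)=1$. Its average over the Galois
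group descends to $W$, and its flow trivializes $(W,\Delta_W)$ near $y$.

\emph{Step 5. Undoing the base change.}
Write again $t=s^k$. The model $W$ is the Proj of the relative section algebra of
$K_W+c\Delta_W$. No exceptional divisor lies in $W_0$, so this algebra is
determined by its restriction to $s\ne0$. There it is the algebra of $K+c\Delta$
on any log resolution of $(Z,D)$, and is independent of all choices. Hence the
group $\mu_k$ acts on $W$. It acts trivially on $W_0$, which is birational to
$Z_0$. After averaging $s\xi$ over $\mu_k$, the local product structures
$W\simeq W_0\times\{s\}$ are equivariant. So $W/\mu_k$ is the required
modification.
\end{proof}

\begin{rem}
Condition (b) cannot be dropped. Let $Z=\{uv=z^2-t^2\}$ and let $D$ be the union
of three general planes of the same family. Then $D_t$ consists of three disjoint
discs and $\chi(Z_t\setminus D_t)=2-3<0$. For the normalization of a
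hypersurface, (b) is supplied by the conductor.
\end{rem}

\bigskip
\section{Topological Triviality for Surfaces}\label{Triv}

The hypotheses of the next theorem are a holomorphic form of equisingularity at
the critical set, a notion introduced in \cite{B2}.

\begin{thm}\label{surf}
Let $F:(\C^3\times\C,0)\to(\C,0)$ and $\Sigma=\{\p_xF=0\}$. Suppose that
\begin{enumerate}
\item[(a)] $\Sigma$ is a surface on which $F$ vanishes;
\item[(b)] for some holomorphic function $z$ we have $\Sigma\cap\{z=0\}=T$, and
the finite map $(z,t):\Sigma\to\C^2$ is a local isomorphism outside $T$;
\item[(c)] the Milnor number of the restriction of $F$ to the fibres of $(z,t)$
is locally constant along $\Sigma\setminus T$.
\end{enumerate}
Then $F$ is topologically trivial along $T$.
\end{thm}

\begin{proof}
\emph{A vector field near $\Sigma\setminus T$.}
At a point of $\Sigma\setminus T$ take coordinates $(w,z,t)$, $w\in\C^2$, with
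$\Sigma=\{w=0\}$. By (c), $F$ is an equisingular family of plane curves. So, see
\cite{Te1},
\begin{equation}\label{c}
|\p_zF|+|\p_tF|\le C|w|\,|\p_wF| ,
\end{equation}
and each branch of $X$ is normalized by a map $(\tau,z,t)\mapsto(w,z,t)$ with
$|w|\sim|\tau|^m$. The Kuo vector field
$\p_t-\p_tF\,\overline{\p_wF}/|\p_wF|^2$ is tangent to the levels of $F$ and $z$.
Patching these fields we get a field $\vv$ near $\Sigma\setminus T$, smooth
outside $\Sigma$, such that
\begin{equation}\label{v}
dt(\vv)=1,\qquad dz(\vv)=dF(\vv)=0,\qquad |\vv-\p_t|\le C|w|\quad\text{locally}.
\end{equation}
The lift of $\vv$ to the normalization of $X$ has $\tau$-component $O(|\tau|)$,
so it is continuous.

\emph{A model of $X$.}
By \eqref{c}, the levels $f_t=\delta\ne0$ are transverse to $\p B_\eps$ for all
small $t$ and $\delta$, and by (a) they are smooth. So the tube
$B_\eps\cap\{|f_t|\le\delta\}$ is homotopy equivalent to $X_t$. For $|t|\ll\delta$
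it is homeomorphic to the contractible tube of $f_0$. Hence $\chi(X_t)=1$. By
(b), each component of the normalization of $\Sigma$ is a bidisc with coordinates
$(u,t)$, where $z$ is a power of $u$. So $\Sigma_t$ is a wedge of discs, and
\[
\chi(X_t\setminus\Sigma_t)=0 .
\]

Let $Z\to X$ be the normalization and $C$ its conductor divisor. Then $K_Z+C$ is
trivial, and the support $D$ of $C$ is the preimage of the non-normal locus
$\Sigma$. Each component of $X$ contains a component of $\Sigma$, hence contains
$T$. So theorem \ref{ineq} applies to each component of $Z$. The corresponding
Euler characteristics are nonnegative and their sum is zero, so they all vanish.
We obtain a proper map $Y\to X$, equal to the normalization over $X\setminus T$,
such that $(Y,\Delta)$ is locally analytically trivial over the $t$-disc. Here
$\Delta$ is the preimage of $\Sigma$. Let $\Theta\subset\Delta$ be the preimage
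of $T$.

Let $D'$ be the normalization of a non-exceptional component of $\Delta$. By
local triviality $D'$ is smooth over the disc. Its central fibre is connected and
not compact, so it contains no compact curve, and $D'\to\Sigma$ is finite. By (b),
$D'$ is a bidisc with coordinates $(u,t)$, in which $z$ is a power of $u$ and
$\Theta$ is given by $u=0$.

Near each $y\in\Theta\cap Y_0$ there is a holomorphic field $\xi$, tangent to
$\Delta$, with $\xi(t)=1$. It can be taken tangent to $\Theta$ as well. Indeed,
it preserves the exceptional components of $\Delta$. If $Y$ or $\Delta$ is
singular at $y$, then the orbit of $y$ consists of singular points, so it lies in
$\Theta$; it is then the curve $u=0$ on each non-exceptional branch of $\Delta$
through $y$. If $Y$ and $\Delta$ are smooth at $y$, then $\Theta$ is locally
either $\Delta$ or a section, and the claim is clear.

\emph{A control function.}
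Take a partition of unity $\varphi_\alpha$ on $Y$, fields $\xi_\alpha$ as above,
and local generators $g_{\alpha i}$ of the ideal of $\Theta$. Put
\[
\ww=\sum_\alpha\varphi_\alpha\xi_\alpha,\qquad
r=\sum_{\alpha,i}\varphi_\alpha|g_{\alpha i}|^2 .
\]
The $\xi_\alpha$ preserve this ideal, so $|\ww r|\le Cr$. For the same reason the
ideal pulls back on each $D'$ to a power of $(u)$. So on $D'$ the function $r$ is
a power of $|u|^2$ times a positive smooth function. Also $\vv=\p_t$ on $D'$, in
the coordinates $(u,t)$. Hence $|\vv r|\le Cr$ on $\Delta\setminus\Theta$. By
continuity, $|\vv r|\le(C+1)r$ over $X\cap\mathcal N$, for some neighbourhood
$\mathcal N$ of $\Sigma\setminus T$ in $\C^4\setminus T$.

Regard $\ww$ as a field on $X\setminus\Sigma=Y\setminus\Delta$. Since $(F,t)$ is a
submersion outside $\Sigma$, it extends to a smooth field on
$\C^4\setminus\Sigma$ with $dt(\ww)=1$ and $dF(\ww)=0$. Let
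$\rho:\C^4\setminus T\to[0,1]$ be smooth, supported in $\mathcal N$, and equal to
$1$ near $\Sigma\setminus T$. On $\C^4\setminus T$ put
\[
\VV=\rho\vv+(1-\rho)\ww .
\]
Then $dt(\VV)=1$, $dF(\VV)=0$, and $|\VV r|\le(C+1)r$ on $X\setminus\Sigma$.

\emph{The flow.}
For small $\lambda\in\C$ let $\Phi_\lambda$ be the time one map of the equation
$\dot p=\lambda\VV(p)$. By \eqref{v}, outside $T$ its solutions are unique, depend
continuously on the data, and preserve $\Sigma$ and its complement. No solution
reaches $T$ in finite time. Outside $X$ this is because $F$ is constant along it,
on $\Sigma$ because $z$ is constant, and on $X\setminus\Sigma$ because $\log r$
has bounded derivative. The field $\VV$ is bounded on the shell
$\eps/2\le|x|\le\eps$. So for small $\lambda$ the solutions starting in
$|x|\le\eps/2$ stay in $|x|\le3\eps/4$, and those starting in $|x|\le3\eps/4$
stay in $|x|<\eps$.

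Put $\Phi_\lambda(0,t)=(0,t+\lambda)$. As in \cite{OA}, continuity along $T$
follows by reversing the flow. Suppose that $p_k\to p\in T$, $\lambda_k\to\lambda$
and $\Phi_{\lambda_k}(p_k)\to q\notin T$. Then
$p_k\to\Phi_{-\lambda}(q)\notin T$, a contradiction. Hence $h(x,t)=\Phi_t(x,0)$ is
a trivialization of $F$, whose inverse is given by $\Phi_{-t}$.
\end{proof}

We recall the L\^e numbers of a germ $f(z,x_2,x_3)$ with one-dimensional critical
locus \cite{Ma1}. Write the curve $\{\p f/\p x_2=\p f/\p x_3=0\}$ as a cycle
$\Gamma_f+\Lambda_f$, where $\Lambda_f$ is the part contained in the critical
locus. Then
\[
\lambda^1(f)=\Lambda_f\cdot\{z=0\},\qquad
\lambda^0(f)=\Gamma_f\cdot\{\p f/\p z=0\}.
\]
They are defined when the set above is indeed a curve and these intersections are
proper.

\begin{proof}[Proof of theorem \ref{le}]
We check the hypotheses of theorem \ref{surf}; compare \cite{B2}. Write the
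surface $\{\p F/\p x_2=\p F/\p x_3=0\}$ as $\Gamma+\Lambda$, where $\Lambda$ is
the part on which $\p F/\p z$ vanishes. For $t\ne0$ the fibres of $\Gamma$ and
$\Lambda$ are $\Gamma_{f_t}$ and $\Lambda_{f_t}$, while
$\Lambda_{f_0}\ge\Lambda_0$. By conservation of intersection numbers, the
constancy of $\lambda^1$ gives $\Lambda_{f_0}=\Lambda_0$ and
$\Lambda\cap\{z=0\}=T$. Then $\Gamma_{f_0}=\Gamma_0$, and the constancy of
$\lambda^0$ gives $\Gamma\cap\{\p F/\p z=0\}\subset T$.

Thus $\Sigma$ is the support of $\Lambda$. Every component of $\Sigma_t$ meets
$z=0$, so it contains the origin, and $F$ vanishes on $\Sigma$. Near a point of
$\Sigma\setminus T$ the surface $\Gamma$ is absent. Hence all critical points of
the restrictions of $F$ to the fibres of $(z,t)$ lie on the zero level. By the
non-splitting theorem of Gabrielov, Lazzeri and L\^e \cite{Le}, each of these
restrictions has just one critical point, whose Milnor number is then constant.
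This gives (b) and (c).
\end{proof}

\bigskip
\section{A Lefschetz-type Theorem}\label{Lef}

Let $P$ be an analytic space and $E\subset P$ the complement of a closed analytic
subset. For $p\in P$ let $E_p$ be the intersection of $E$ with a small ball about
$p$. For $q$ close to $p$ there is an inclusion $E_q\to E_p$. We say that $E$ is
\emph{locally constant along} a subset $R$ if this inclusion is a homotopy
equivalence whenever $p\in R$ and $q\in R$ is close enough to $p$.

\begin{thm}\label{lef}
Let $U$ be the complement of a hypersurface in $(\C^N,0)$. Let
$S\subset(\C^N,0)$ be an irreducible analytic germ of dimension $d\ge2$, with a
Whitney stratification in which a smooth curve $T\ni0$ is a stratum. Suppose
that, outside the origin, $U$ is locally constant along each stratum of $S$. Then
$U_q\to U_0$ is $(d-1)$-connected for $q\in T\setminus0$ close to the origin.
\end{thm}

No transversality between $S$ and the hypersurface is assumed. We shall take $S$
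inside its singular locus.

The proof needs some formalism. For compact $Q\subset P$ let $E(Q)$ be the system
of the sets $E\cap V$, where $V$ runs over the neighbourhoods of $Q$. Coverings
and cohomology of $E(Q)$ are defined as direct limits. For $Q'\subset Q$, call
$E(Q')\to E(Q)$ an \emph{equivalence} if it induces an equivalence of the
categories of coverings, and an isomorphism in cohomology for every local system
on $E(Q)$. If $Q$ and $Q'$ are subanalytic, these systems are represented by
regular neighbourhoods, and an equivalence is a homotopy equivalence by
Whitehead's theorem.

The coverings of the sets $E\cap V$ form a stack on $P$, and their cohomology
with local coefficients is computed by a complex of sheaves on $P$. The limits
above are the sections of these over $Q$. Hence proper base change, gluing along
closed subsets, and the triviality of locally constant objects on an interval
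give the following rules.
\begin{enumerate}
\item[(R1)] Let $Q'\subset Q$ and let $\varphi$ be a continuous map from $Q$ to a
Hausdorff space. If $E(Q'\cap\varphi\inv(b))\to E(\varphi\inv(b))$ is an
equivalence for every $b$, then so is $E(Q')\to E(Q)$.
\item[(R2)] If $E(Q\cap Q')\to E(Q')$ is an equivalence, then so is
$E(Q)\to E(Q\cup Q')$.
\item[(R3)] If $E$ is locally constant along an arc $Q$, then $E_p\to E(Q)$ is
an equivalence for every $p\in Q$.
\end{enumerate}

We also use the local Lefschetz theorem of Hamm and L\^e \cite[II.1.4]{HL}, see
also \cite[II.1.3]{GM}. Let $P$ be embedded in an affine space, and let $E$ be
smooth of pure dimension $e$, with $0\in P\setminus E$. Let $L$ be the link at $0$
of a subspace of $P$ defined by $k$ equations. Then $E(L)\to E_0$ is
$(e-k-1)$-connected. As in the connectedness theorems of Fulton--Hansen and
Deligne \cite{FL}, we apply it to a diagonal.

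\begin{proof}[Proof of theorem \ref{lef}]
Take coordinates $(x,t)$ in which $T$ is the $t$-axis. Let $A$ be the open
stratum of $S$ with the hyperplane $t=0$ removed. Put
\[
P=S\times\C^N,\qquad E=A\times U ,
\]
and identify $S$ with the diagonal in $P$. The manifold $E$ has dimension $d+N$,
and the diagonal is defined by $N$ equations. Let
$L=S\cap\{|x|^2+|t|^2=\eps^2\}$. Then
\begin{equation}\label{hl}
E(L)\longrightarrow E_0\simeq A_0\times U_0\quad\text{is $(d-1)$-connected.}
\end{equation}

Let $K$ be the circle $L\cap T$. We claim that $E(K)\to E(L)$ is an equivalence.

By the Whitney conditions and the first isotopy lemma, $S$ is the product of the
$t$-disc and of the cone over a compact space $\Lambda$, compatibly with the
strata and with the functions $|x|$ and $t$. Thus
$L\setminus K\simeq\Lambda\times\{|t|<\eps\}$. Fix $p\in\Lambda$. For $0<r<\eps$
let $D_r\subset L$ be the disc $p\times\{|t|\le r\}$. It lies in one stratum and
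misses the origin. We first show that
\begin{equation}\label{disc}
E(\p D_r)\to E(D_r)\quad\text{is an equivalence.}
\end{equation}

Both $A$ and $U$, and hence $E$, are locally constant along $D_r$ minus its
centre. Let $r'<r$. By (R3), and (R1) for the map $\arg t$, both boundary circles
of the annulus $r'\le|t|\le r$ induce equivalences. By (R2), so does
$D_{r'}\subset D_r$. Hence it suffices to prove \eqref{disc} for one small $r$.

Let $B\subset\C^N$ be a small closed ball about the centre of $D_r$. Take $r$ so
small that $U_q\to U(B)$ is an equivalence for all $q\in D_r$. Let $Q$ be $D_r$ or
$\p D_r$, and apply (R1) to the projection $Q\times B\to Q$ and to the diagonal
copy of $Q$. We find that
\[
E(Q)\longrightarrow E(Q\times B)=A(Q)\times U(B)
\]
is an equivalence. Finally, by the product structure of $S$, the map
$A(\p D_r)\to A(D_r)$ is the product of an identity and of the inclusion of a
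circle in a punctured disc. This proves \eqref{disc}.

Put $L_r=L\cap\{|t|\ge r\}$. By \eqref{disc}, (R1) for the projection to
$\Lambda$, and (R2), the map $E(L_r)\to E(L)$ is an equivalence. As $r\to\eps$ the
sets $L_r$ shrink to $K$, and the claim follows.

By \eqref{hl}, $E(K)\to A_0\times U_0$ is therefore $(d-1)$-connected. Map both
sides to the circle by $\arg t$, evaluated on the factor $A$. Near the origin,
$T\setminus0$ is a stratum of a Whitney stratification of $P$ adapted to $E$. So
$E(K)$ is a bundle over $K$ with fibre $A_q\times U_q$. On the other hand
$A_0\simeq A_q\times S^1$. The induced map of homotopy fibres
\[
A_q\times U_q\longrightarrow A_q\times U_0
\]
is then $(d-1)$-connected. It is the product of a homotopy equivalence and of
$U_q\to U_0$, which ends the proof.
\end{proof}

\bigskip
\section{Constancy of the Milnor Fibration}\label{Fib}

Let $F$ be a reduced holomorphic function on a manifold of dimension $N$, let
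$\Sigma$ be the singular locus of $X=F\inv(0)$, and let $U$ be the complement of
$X$. Call a Whitney stratification $\cS$ of $\Sigma$ \emph{$\chi$-constant} if
$p\mapsto\chi(M_p)$ is constant on each stratum. The following lemma is known;
compare \cite{Ma2}.

\begin{lem}\label{thom}
Let $R$ be a stratum of a $\chi$-constant stratification and let $p\in R$. Then
every limit at $p$ of the hyperplanes $\ker dF$ contains $T_pR$. For $q\in R$
close to $p$, the inclusion $M_q\to M_p$ is an integral homology equivalence.
\end{lem}

\begin{proof}
The limits of $\ker dF$ at the points of $\Sigma$ form the projectivized support
of the characteristic cycle of the function $\chi(M_p)-1$
\cite[Theorem 2.3]{PP}. This function is constant on the strata, so its
characteristic cycle lies in the union of their conormal bundles. This is the
first assertion. Over any field, the vanishing cycles of $F$ are a shifted
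perverse sheaf with the same characteristic cycle, up to sign. Hence their
microsupport lies in the same union, and they are locally constant on the strata
\cite[8.4.1]{KS}.
\end{proof}

The first assertion is Thom's condition $(a_F)$, and we use its standard
consequences. Restricting $F$ to a submanifold transverse to $R$ at $p$ does not
change the homotopy type of $M_p$. More precisely, suppose that the $t$-axis lies
in $R$. Then $\Sigma=\{\p_xF=0\}$, and for $|t|,|c|\ll\eps$ and $c\ne0$ the levels
$f_t=c$ are transverse to $\p B_\eps$. So the manifolds
\begin{equation}\label{pair}
M=\{f_t=c\}\cap B_\eps
\end{equation}
form a bundle over the set of such $(t,c)$, and $M\simeq M_0$. For $t\ne0$ and
$|c|\ll\eps'\ll|t|$, the part $M'=M\cap B_{\eps'}$ is the Milnor fibre of $f_t$.
The inclusion $M'\subset M$ represents $M_q\to M_0$, where $q=(0,t)$. By Morse
theory for $|x|^2$, the manifold $M$ is obtained from $M'$ by attaching handles
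of index at most $\dim_\C M=N-2$.

\begin{proof}[Proof of theorem \ref{main} (ii)]
Here $\Sigma$ is a surface and $\Sigma\setminus T$ is a union of two-dimensional
strata. We have just seen that (a) of theorem \ref{surf} holds. By the Whitney
conditions, $\Sigma$ is equimultiple along $T$ and its generic polar curve
relative to $t$ is empty \cite{Te2}. So (b) holds for a generic linear form
$z(x)$. The fibres of $(z,t)$ are transverse to $\Sigma\setminus T$. Hence the
Milnor number in (c) equals $1-\chi(M_p)$, and it is locally constant.
\end{proof}

\begin{thm}\label{homotopy}
If $\cS$ is $\chi$-constant, then $U$ is locally constant along each stratum of
$\cS$.
\end{thm}

\begin{proof}
The map $\arg F:U_p\to S^1$ has homotopy fibre $M_p$. So $U_q\to U_p$ is
$k$-connected, or a homotopy equivalence, exactly when $M_q\to M_p$ is.

We use induction on $N$. For $N\le2$ the strata are points. Choose a Whitney
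stratification $\cS'$ of the ambient manifold in which $X$ and all strata of
$\cS$ are unions of strata. Near a point of a positive-dimensional stratum of
$\cS'$, the whole stratified space is topologically the product of a normal slice
and a disc. The slice is transverse to $\cS$, so $\cS$ induces a $\chi$-constant
stratification on it. By induction the theorem holds near this point.

The remaining points are isolated. Let $0$ be one of them and let $R\in\cS$
contain it. We may assume $\dim R\ge1$. Choose a smooth curve germ $T\subset R$
through $0$ and make it a stratum; the stratification remains Whitney and
$\chi$-constant. As $R\setminus0$ is connected near $0$, it suffices to show that
$M_q\to M_0$ is a homotopy equivalence for $q\in T\setminus0$.

If $\dim_0\Sigma\le N-3$, both Milnor fibres are simply connected \cite{KaM}, and
lemma \ref{thom} applies. So let $\dim_0\Sigma=N-2$. If $N=3$, we have a
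$\mu$-constant family of plane curves, which is topologically trivial. If $N=4$,
the family is topologically trivial along $T$ by theorem \ref{main} (ii).

Let $N\ge5$, and let $S$ be a component of $(\Sigma,0)$ of dimension $N-2$. It is
a union of strata and contains $T$. Outside the origin $U$ is locally constant
along these strata. By theorem \ref{lef}, the pair $(M,M')$ of \eqref{pair} is
$(N-3)$-connected. Since $N-3\ge2$, the spaces $M'$ and $M$ have the same
fundamental group $\pi$.

The chain complex of $(M,M')$ with coefficients in $\Z[\pi]$ is a finite free
complex in degrees at most $N-2$, and it is exact below $N-2$. So its only
homology module $H$ is finitely generated and stably free. The rank of $H$ is
$\pm(\chi(M)-\chi(M'))=0$, that is, $H\oplus\Z[\pi]^k\simeq\Z[\pi]^k$ for some $k$.
By Kaplansky's theorem \cite{Kap}, every surjective endomorphism of $\Z[\pi]^k$ is
injective. Hence $H=0$, and $M'\subset M$ is a homotopy equivalence by
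Whitehead's theorem.
\end{proof}

\begin{proof}[Proof of theorem \ref{main} (i)]
Fix a small $t\ne0$ and let $c$ run over a very small circle. The manifolds $M$ of
\eqref{pair} form a bundle isomorphic to the Milnor fibration of $f_0$. The $M'$
form a subbundle, which is the Milnor fibration of $f_t$. By theorem
\ref{homotopy}, $M'\subset M$ is a homotopy equivalence.

Let $W=M\setminus\operatorname{int}M'$. Both $M'$ and $M$ have real dimension
$2n-2$ and are built from handles of index at most $n-1$, and $W$ is built from
$\p M'$ by such handles. The dual handles have index at least $n-1\ge3$. Hence the
inclusions $\p M'\subset M'$ and $\p M\subset W\subset M$ induce isomorphisms on
$\pi_1$. So does $\p M'\subset W$. By excision,
\[
H_*(W,\p M';\Z[\pi])=H_*(M,M';\Z[\pi])=0 .
\]
By duality $W$ is an $h$-cobordism, of dimension at least $6$. Whatever its
torsion, $W\setminus\p M$ is diffeomorphic to $\p M'\times[0,\infty)$ \cite{St}.

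Choose a monodromy of $M$ which preserves $M'$ and is a product near $\p M'$. On
$\p M'\times[0,\infty)$ it differs from a product by a diffeomorphism $\kappa$,
equal to the identity near $\p M'\times0$. Conjugate $\kappa$ by translations
tending to infinity, extending it by the identity. This is a smooth isotopy from
$\kappa$ to the identity. So the bundle with fibre $\operatorname{int}M$ is
obtained from the bundle with fibre $M'$ by adding an open collar, and the two
Milnor fibrations are isomorphic.
\end{proof}

Finally we return to the inequality under which Parusi\'nski \cite{Pa}
trivialized the families $f(x)+tg(x)$, now for an arbitrary dependence on $t$.

\begin{cor}
Let $F:(\C^n\times\C,0)\to(\C,0)$ be reduced, with critical locus
$\Sigma\ne\emptyset$, and suppose that near the origin
\[
|\p_tF(x,t)|\ll|\p F(x,t)|\qquad\text{as}\quad(x,t)\to\Sigma .
\]
Then the conclusions of theorem \ref{main} hold.
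\end{cor}

\begin{proof}
Let $A_j$ be the varieties whose conormal spaces occur in the characteristic
cycle of $\chi(M_p)-1$. As in lemma \ref{thom}, these conormal spaces consist of
the limits of $\ker dF$ along $\Sigma$, so $\bigcup A_j=\Sigma$. By assumption all
these limits contain $\p_t$. Hence $\p_t$ is tangent to each $A_j$, and
$A_j=A_j'\times\C$. Take a Whitney stratification of $\bigcup A_j'$ in which the
origin is a stratum and each $A_j'$ is a union of strata, and multiply it by $\C$.
The function $\chi(M_p)-1$ is a linear combination of the Euler obstructions of
the $A_j$. So this stratification is $\chi$-constant.
\end{proof}

\begin{rem}
Two questions are left open for $n\ge4$. We do not know whether constant L\^e
numbers alone imply the conclusion of theorem \ref{main} (i); theorem \ref{lef}
uses the Whitney stratification of $\Sigma$. Nor have we proved topological
triviality. For this one would have to control the local fundamental groups of
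$X\setminus\Sigma$, and there the argument of section \ref{Lef} gives one degree
of connectivity less.
\end{rem}

\end{document}
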